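\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\dv}{div}
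\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Real}{Re}

\title[Stability of Plateau junctions in foams]{Stability of Plateau junctions in foams: 3D Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a three-dimensional dry foam that is driven by surface tension and resisted by the viscosity of the gas in its bubbles. The gas obeys the Stokes equations. The films meet in threes along lines, the lines meet in fours at tetrahedral points, and all of these junctions are free to move. We prove that every smooth foam obeying Plateau's laws launches a solution that continues to obey them, and that this solution is unique once a parametrization is fixed. We also prove that near a smooth, strictly stable equilibrium solutions exist globally and converge exponentially to a rigid motion of the equilibrium. This applies to the standard triple bubble with nearly equal volumes. The main step is a resolvent estimate in Morrey spaces that holds uniformly up to the lines and the tetrahedral points.
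\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equations of motion}

A dry foam is a collection of gas bubbles separated by thin films. Its singularities are described by Plateau's laws, which Taylor \cite{Tay} proved for area minimizers. Let $e_1,\dots,e_4$ be the vertices of a regular tetrahedron inscribed in the unit sphere, and let
\[
\mathsf T=\bigcup_{i<j}\{se_i+te_j \mid s,t\ge0\}.
\]
Away from the origin, the tangent cone of $\mathsf T$ is either a plane $\mathsf P$ or a union $\mathsf Y$ of three half-planes meeting at $120^\circ$. We call $\varnothing$, $\mathsf P$, $\mathsf Y$, and $\mathsf T$ the \emph{model cones}.

\begin{dfn}
A compact set $\Sigma\subset\R^3$ is a \emph{Plateau foam} if each $x\in\Sigma$ lies in the domain of a smooth chart $\kappa$ of $\R^3$ that maps $\Sigma$ onto a relatively open part of $\mathsf T$, with $\nabla\kappa(x)$ orthogonal. The strata of $\Sigma$ are its \emph{sheets}, \emph{lines}, and \emph{vertices}, and $\Gamma$ is the union of the lines and vertices. The components of $\R^3\setminus\Sigma$ are the \emph{chambers}. We require each sheet to separate two different chambers, so that the chambers are Lipschitz domains.
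\end{dfn}

We fix such a $\Sigma$ and describe the moving foam as $\Sigma(t)=\Phi(t)(\Sigma)$, where $\Phi(t)$ is bi-Lipschitz on $\R^3$ and $C^1$ on each sheet up to its boundary. All bubbles contain the same gas and all films have the same tension. We neglect inertia and scale the viscosity and tension to $1$. The velocity $u(t)$ is a solenoidal field in $\dot H^1=\{u\in L^6(\R^3)\mid\nabla u\in L^2\}$, and the equations of motion are
\begin{equation}\label{flow}
\begin{cases}
\int_{\R^3}\nabla u:\nabla v=-\int_{\Sigma(t)}\dv_{\Sigma(t)}v&\text{for all solenoidal }v\in C_c^\infty(\R^3;\R^3)\\
\p_t\Phi-u\circ\Phi\text{ is tangent to }\Sigma(t)&\text{on the sheets}\\
\nu_1+\nu_2+\nu_3=0&\text{on the lines of }\Sigma(t).
\end{cases}
\end{equation}
Here the $\nu_i$ are the outward unit conormals of the three sheets. The first equation is the Stokes system in the chambers, with a stress jump equal to the mean curvature vector. The second says that the films move with the gas. The third is the $120^\circ$ law, and it forces the tetrahedral angles at the vertices.

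\subsection{Equilibria}

Let $V_1,\dots,V_N$ be the volumes of the bounded chambers. The foam $\Sigma$ is an \emph{equilibrium} if it is a critical point of $\J=\operatorname{Area}-\sum p_kV_k$ for some constants $p_k$. Then $u=0$. For a vector field $v$ we write $v^\perp=(v\cdot n)n$ for its normal part on the sheets. The second variation of $\J$ at an equilibrium depends only on normal parts, and it has the form
\begin{equation}\label{Qform}
\Q(\eta,\psi)=\int_\Sigma\nabla\eta\cdot\nabla\psi-\abs{\mathrm{II}}^2\eta\psi-\int_\Gamma\sum_{i=1}^3q_i\eta_i\psi_i
\end{equation}
with smooth $q_i$; see \cite{HMRR}. The formula comes from the divergence theorem on each sheet, so the vertices do not contribute. We write $c_k(\eta)$ for the first variation of $V_k$.

\begin{dfn}\label{strict}
An equilibrium is \emph{strictly stable} if the following holds. Let $\eta$ be the normal part of a continuous vector field that is $C^{1,\gamma}$ on each closed sheet for some $\gamma>0$, and suppose that all $c_k(\eta)$ vanish. Then $\Q(\eta,\eta)\ge0$, with equality only if $\eta$ is the normal part of an infinitesimal rigid motion.
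\end{dfn}

\subsection{Previous work}

For a smooth closed interface, viscous flow with surface tension is well understood; see for instance K\"ohne--Pr\"uss--Wilke \cite{KPW} and Matioc--Prokert \cite{MP}. Abels \cite{Abe} constructed generalized two-phase solutions. For foams, Saye--Sethian \cite{SS} computed the motion of a network of films coupled to an incompressible viscous gas.

Classical solutions with junctions are known for other flows, provided the junctions are smooth closed lines. Depner--Garcke--Kohsaka \cite{DGK} and Schulze--White \cite{SW} treated mean curvature flow, and Garcke--G\"o{\ss}wein \cite{GG} proved the stability of double bubbles under surface diffusion. These results exclude tetrahedral points. The weak mean curvature flows of Kim--Tonegawa \cite{KT} allow them, but give no control of the junctions.

The closest work for viscous fluids concerns contact lines on a solid wall. Guo--Tice \cite{GT} proved decay estimates in two dimensions for all contact angles. Their key step converts viscous dissipation into almost $3/2$ derivatives of the free surface. It does so by testing the weak formulation with solenoidal fields whose normal traces are truncated fractional powers of the capillary operator applied to the surface. Guo--Tice--Yang \cite{GTY} obtained a priori estimates in three dimensions by also differentiating along a smooth closed contact line. Gnann--Kn\"upfer--Lam--Masmoudi--Sauer \cite{GKLMS} treated a fixed small angle in two dimensions.

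A three-dimensional foam typically has vertices as soon as it has three bubbles, and at a vertex there is no direction along which to differentiate. We know of no earlier existence theorem in a class that preserves moving tetrahedral points, either for \eqref{flow} or for the other flows above.

\subsection{Problem reformulation}

Write $\Phi=\id+\vp$ on $\Sigma$. Let $Q(\vp)$ be the derivative of the area element of $\Phi$ with respect to $\nabla_\Sigma\Phi$, so that
\[
\int_{\Phi(\Sigma)}\dv_{\Phi(\Sigma)}v=\int_\Sigma Q(\vp):\nabla_\Sigma(v\circ\Phi).
\]
For any tensor $Q$ on the sheets we define its \emph{line force} on $\Gamma$ by $\bb Q=\sum_{i=1}^3Q_i\nu_i$. Let $e$ be a unit tangent of $\Gamma$. Then $\bb Q(\vp)$ is $\abs{\p_e\Phi}$ times the sum of the conormals of $\Phi(\Sigma)$, so the $120^\circ$ law reads $\bb Q(\vp)=0$. For every $\vp$ we have
\begin{equation}\label{identities}
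\bb Q(\vp)\cdot\p_e\Phi=0\text{ on }\Gamma,\qquad\sum_{j=1}^4\frac{\p_{e_j}\Phi\times\bb_jQ(\vp)}{\abs{\p_{e_j}\Phi}^2}=0\text{ at each vertex}.
\end{equation}
Here $e_j$ is the outgoing tangent of the $j$th line at the vertex and $\bb_j$ is the limit of $\bb$ along that line. The second identity holds because each of the six sectors contributes opposite unit normals through its two edges.

\section{Main results and discussion}

\subsection{Function spaces and other notation}

\emph{Piecewise spaces:} Function spaces on $\Sigma$ are understood sheet by sheet, up to the boundary, and those on $\Gamma$ line by line. A subscript $c$ denotes the subspace of $\R^3$-valued functions that are continuous on all of $\Sigma$. We identify a normal field $\eta$ locally with the scalar $\eta\cdot n$. Along a line we orient the normals so that $n_1+n_2+n_3=0$, and we call $\eta$ \emph{compatible} if $\eta_1+\eta_2+\eta_3=0$ there. This means that the $\eta_i$ are the normal components of one vector. Let $\N$ be the space of compatible normal fields in $H^1$.

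\emph{Morrey spaces:} We fix $0<\beta<\alpha$, where $\alpha\le1/12$ is the absolute constant of Theorem \ref{decay}. In the bulk we set
\[
\norm{M}_\M=\norm M_{L^2(\R^3)}+\sup_{x,r}r^{-1/2-\beta}\norm M_{L^2(B_r(x))},\qquad\A(\R^3)=\{u\in\dot H^1\mid\nabla u\in\M\}.
\]
By Morrey's theorem, $\A(\R^3)\subset C^\beta$. The space $\F$ consists of all $F\in(\dot H^1)^*$ such that $\abs{\langle F,v\rangle}\le Cr^{1/2+\beta}\norm{\nabla v}_{L^2}$ whenever $v$ is supported in a ball of radius $r$.

Let $d=\min\{1,\operatorname{dist}(\cdot,\Gamma)\}$. An \emph{interior disc} is a set $D_r=\Sigma\cap B_r(x)$ with $x\in\Sigma$ and $r\le c\,d(x)$, where $c>0$ is small and fixed. On $\Sigma$ we set
\[
\norm f_\A=\norm f_{C^\beta}+\sup_{D_r}r^{-1/2-\beta}[f]_{H^{1/2}(D_r)},\qquad\norm f_{\A^1}=\norm f_{C^1}+\norm{\nabla f}_\A,
\]
where $[\cdot]_{H^{1/2}}$ is the Gagliardo seminorm. The space $\A$ is an algebra on which smooth functions act smoothly by composition. It contains every $f\in C^\beta$ with $\abs{\nabla f}\ls d^{\beta-1}$, and $C^1$ embeds in it compactly. Let $X_0$ and $X_1$ be the compatible normal fields in $\A$ and $\A^1$. Finally, let
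\[
Y=\Big\{g\in C^\beta(\Gamma;\R^3)\ \Big\vert\ g\cdot e=0,\text{ and }\sum_je_j\times g_j=0\text{ at each vertex}\Big\}.
\]

\emph{Time-dependent spaces:} We fix $\theta=1/10$ and, on a time interval starting at $0$, we set
\begin{align*}
\norm\vp_\E&=\norm\vp_{C^\theta(\A^1)}+\norm{\p_t\vp}_{C^\theta(\A)}+\norm\vp_{C^{\theta+\beta}(C^1)},\\
\norm{(f,g)}_\FF&=\norm f_{C^\theta(X_0)}+\norm g_{C^\theta(Y)}+\norm g_{C^{\theta+\beta}(C^0)}.
\end{align*}
The space $\E_0$ consists of the $X_1$-valued $\eta\in\E$ with $\eta(0)=\p_t\eta(0)=0$, and $\FF_0$ consists of the pairs that vanish at $t=0$. On $[0,\infty)$ we write $\E_0^\omega=e^{\omega t}\E_0$ and $\FF_0^\omega=e^{\omega t}\FF_0$.

\emph{Constants:} Implicit constants in $\ls$ depend only on $\Sigma$ and $\beta$. Spaces are complexified when a spectral parameter appears.

\subsection{Main results and discussion}

We call a $C^2$ diffeomorphism $\Psi$ of $\R^3$ \emph{admissible} if $\Psi(\Sigma)$ obeys the $120^\circ$ law. In particular $\Psi=\id$ is admissible. Since \eqref{flow} does not determine tangential motion, we must fix a parametrization. We use the background motion $\vp_*$ built from $\Psi$ in \eqref{background}, and the operator $\G$ of Lemma \ref{gauge}, which completes a compatible normal field to a continuous vector field.

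\begin{thm}\label{local}
Let $\Sigma$ be a Plateau foam. There exist $\delta,T>0$ such that for every admissible $\Psi$ with $\norm{\Psi-\id}_{C^2}\le\delta$, the problem \eqref{flow} has exactly one solution on $[0,T]$ of the form
\[
\Phi=\id+\vp_*+\G\eta\quad\text{on }\Sigma,\qquad\eta\in\E_0.
\]
It satisfies $\Phi(0)=\Psi$ on $\Sigma$, conserves the volume of each chamber, and depends continuously on $\Psi$. In particular, the sheets remain $C^{1,\beta}$ up to the lines and vertices, and Plateau's laws hold for all $t\in[0,T]$.
\end{thm}

\begin{thm}\label{global}
Let the Plateau foam $\Sigma$ be a strictly stable equilibrium. There exist $\delta,\omega,C>0$ with the following property. If $\Psi$ is admissible, preserves the volume of each chamber, and obeys $\norm{\Psi-\id}_{C^2}\le\delta$, then \eqref{flow} has a solution on $[0,\infty)$ with $\Phi(0)=\Psi$ on $\Sigma$. Moreover, there is a rigid motion $R$ such that
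\[
\norm{R-\id}_{C^1(\Sigma)}+\sup_{t\ge0}e^{\omega t}\norm{\Phi(t)-R}_{C^{1,\beta}(\Sigma)}\le C\norm{\Psi-\id}_{C^2}.
\]
\end{thm}

The standard triple bubble is the image of $\mathsf T\cup\{\infty\}$ under a M\"obius map. It is an equilibrium Plateau foam with six sheets, four lines, and two vertices.

\begin{thm}\label{triple}
A standard triple bubble is strictly stable if the centroids of its three bounded chambers are not collinear. Hence Theorem \ref{global} applies whenever the three volumes are sufficiently close to equal.
\end{thm}

These results have three limitations. We do not treat inertia or unequal viscosities. Uniqueness is proved within the chosen parametrization, and we do not compare different parametrizations. Finally, the equilibrium in Theorem \ref{global} must be smooth up to its vertices, which holds for spherical clusters but is not expected in general.

\subsection{Technical overview and layout of paper}

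The linearized problem has the form $\lambda\eta-u^\perp=f$, where $u$ is the Stokes flow driven by $\Delta\eta$. Following \cite{GT}, we estimate $u$ by an energy argument and then recover $\eta$ by testing the weak formulation with lifts of surface functions. At the energy level this gives about $3/2$ derivatives of $\eta$, which is too few to control the slope of a two-dimensional sheet. We therefore carry out both steps on every ball, at every scale. A growth bound $\int_{B_r}\abs{\nabla u}^2\ls r^{1+2\beta}$ is enough to give $\eta\in C^{1,\beta}$, however small $\beta>0$ may be, and its proof uses no derivatives along the lines.

Eliminating $\eta$ leaves the form $\int\abs{\nabla u}^2+\lambda^{-1}\int_\Sigma\abs{\nabla u^\perp}^2$. At scales above $1/\abs\lambda$ the films are nearly invisible. At scales below $1/\abs\lambda$ the problem splits into a Laplace problem on the films and a Stokes problem with $u^\perp=0$. For the latter we adapt the argument that Kozlov--Maz'ya--Schwab \cite{KMS} gave for the Dirichlet problem in a cone. Only boundedly many dyadic scales lie between the two regimes, so the estimate is uniform in $\lambda$.

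Section \ref{sec:tools} collects basic tools, and Section \ref{sec:cones} proves the decay estimate in cones. Section \ref{sec:linear} solves the linear problem. Section \ref{sec:nonlinear} proves Theorems \ref{local} and \ref{global}, and Appendix \ref{sec:triple} proves Theorem \ref{triple}.

\section{Basic tools}\label{sec:tools}

We use Campanato's iteration lemma \cite[Chapter III]{Gia} in the following form. Suppose that $h\ge0$ is nondecreasing and $h(\rho)\le A((\rho/r)^s+\delta)h(r)+Br^{s'}$ for $\rho\le r\le r_0$, where $0<s'<s$. If $\delta\le\delta_0(A,s,s')$, then $h(\rho)\le C(\rho/r_0)^{s'}h(r_0)+CB\rho^{s'}$. We also use the Bogovskii operator \cite[Chapter III]{Gal}, which solves $\dv z=h$ with $z\in H^1_0$ for mean-zero $h\in L^2$ on a bounded Lipschitz domain.

\subsection{Traces and forces}

A \emph{Whitney ball} is a ball of $\R^3$ whose radius is a small fixed multiple of $d$. Suppose that $B_r$ lies within distance $Cr$ of $\Gamma$ and that $r\le1$. A Whitney cover of $B_r\setminus\Gamma$ contains $O(r/s)$ balls of radius about $s$. Its radii $s_j$ therefore obey
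\begin{equation}\label{whitney}
\sum_js_j^{1+\gamma}\le C_\gamma r^{1+\gamma}\quad\text{for }\gamma>0.
\end{equation}

\begin{lem}\label{trace}
The trace maps $\A(\R^3)$ boundedly onto $\A_c$. It has a bounded right inverse whose values are supported in a fixed ball.
\end{lem}
\begin{proof}
Boundedness follows from Morrey's theorem and the scaled trace inequality. Given $f\in\A_c$, we use the averaging extension of \cite{JW}, namely $\tilde f=\sum\chi_If_I$, multiplied by a cutoff. Here $I$ runs over the Whitney cubes of $\R^3\setminus\Sigma$, $\{\chi_I\}$ is a partition of unity, and $f_I$ is the mean of $f$ on $\Sigma\cap CI$. If $I$ has side $l$, then
\[
\int_I\abs{\nabla\tilde f}^2\ls l^{-3}\iint_{(\Sigma\cap C'I)^2}\abs{f(x)-f(y)}^2,\qquad\abs{\nabla\tilde f}\ls l^{\beta-1}\norm f_{C^\beta}\text{ on }I.
\]
Let $B_s$ be a ball with $s\ll d$. We sum the first bound if $B_s$ is within $Cs$ of $\Sigma$, and use the second otherwise. This gives $\int_{B_s}\abs{\nabla\tilde f}^2\ls s^{1+2\beta}\norm f_\A^2$. All other balls are handled by \eqref{whitney}.
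\end{proof}

Let $W=\{v\in\dot H^1\mid v^\perp\in\N\}$, and let $W_0(B)$ consist of those $v\in W$ that vanish outside $B$. We use the same notation on the model cones.

\begin{lem}\label{force}
Let $Q\in\A$, $k\in L^\infty(\Sigma)$, and $q\in C^0(\Gamma)$ satisfy $\bb Q+q=0$. For smooth $v$ set
\[
\langle F,v\rangle=\int_\Sigma Q:\nabla_\Sigma v+k\cdot v+\int_\Gamma q\cdot v.
\]
Then $\norm F_\F\ls\norm Q_\A+\norm k_{L^\infty}$. If $Q=n\otimes G$ for a tangent field $G$, then the formula remains valid for $v\in W$.
\end{lem}
\begin{proof}
Normalize the right side to $1$, and let $v$ be supported in $B_r$ with $r\le1$. The $k$ term is $O(r^{3/2}\norm{\nabla v}_{L^2})$. Let $\{\chi_j\}$ be a partition of unity subordinate to Whitney balls $B_j$. We subtract from $Q$ its mean on $\Sigma\cap B_j$ and use the duality of $H^{1/2}$ and $H^{-1/2}$. The mean contributes only a curvature term, so
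\[
\Big\vert\int_\Sigma Q:\nabla_\Sigma(\chi_jv)\Big\vert\ls s_j^{1/2+\beta}\big(\norm{\nabla v}_{L^2(B_j)}+s_j^{-1}\norm v_{L^2(B_j)}\big).
\]
If $B_r$ is far from $\Gamma$ relative to $r$, the same bound applies to $B_r$ itself. Otherwise we sum, using \eqref{whitney} and Hardy's inequality $\int d^{\beta-2}\abs v^2\ls r^\beta\int\abs{\nabla v}^2$. The sum is $O(r^{1/2+\beta}\norm{\nabla v}_{L^2})$.

Let $\vartheta$ be one minus a partial sum of the $\chi_j$. As the support of $\vartheta$ shrinks to $\Gamma$, we have
\begin{equation}\label{linelimit}
\int_\Sigma Q:\nabla_\Sigma(\vartheta v)\to\int_\Gamma\bb Q\cdot v.
\end{equation}
For $Q\in C^1$ this is the divergence theorem, and it extends to continuous $Q$ because $\nabla_\Sigma(\vartheta v)$ is bounded in $L^1(\Sigma)$. The limit cancels the $q$ term. Larger supports are treated with a fixed partition of unity.

For the last assertion, let $\vartheta$ be the logarithmic cutoff that equals $1$ for $d\le\delta^2$ and $0$ for $d\ge\delta$. The logarithmic Hardy inequality gives $\vartheta v\to0$ in $H^1$. The formula holds for $(1-\vartheta)v$ by local approximation on the sheets. Finally, \eqref{linelimit} still holds, since it now involves only $v^\perp\in H^1(\Sigma)$.
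\end{proof}

\begin{lem}\label{stokes}
The map $(u,p)\mapsto(-\Delta u+\nabla p,\dv u)$ is an isomorphism from $\A(\R^3)\times\M$ onto $\F\times\M$.
\end{lem}
\begin{proof}
Comparison with harmonic functions and the iteration lemma show that $(-\Delta)^{-1}$ maps $\F$ to $\A(\R^3)$. The Riesz transforms are bounded on $\M$ by \cite{Pee}.
\end{proof}

We write $\mathcal SF$ for the solenoidal velocity with force $F$.

\subsection{Extension from the lines}

We need one construction on a sector with oblique coordinates $s,t\ge0$. Let $h\in C^\beta$ be given on the edge $\{t=0\}$. Extend it to $s<0$ by even or odd reflection, the latter only when $h(0)=0$, and set
\begin{equation}\label{smoothing}
\tilde h(s,t)=\int h(s-ty)\rho(y)\,dy,
\end{equation}
where $\rho$ is an even mollifier. Then $\tilde h\in C^\beta$ and $\abs{\nabla\tilde h}\ls t^{\beta-1}$, so $\tilde h\in\A$. The odd version vanishes on $\{s=0\}$. Differentiating \eqref{smoothing} shows that it also maps $C^1$ to $C^1$ and $C^{1,\beta}$ to $\A^1$.

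Using charts and cutoffs, the odd version gives an operator $\mathcal W$ that extends vector fields on $\Gamma$ vanishing at the vertices to continuous fields on $\Sigma$.

The even version, multiplied by a suitable field in the direction $\p_t$, gives a tangent field with prescribed conormal component on one edge and zero conormal component on the other. We obtain a linear map $\LL:C^\beta(\Gamma;\R^3)\to\A$ with $\bb\LL g=g$. If $g\cdot e=0$, then $g=\frac23\sum(g\cdot n_i)n_i$, so we may arrange that
\begin{equation}\label{Glift}
\LL g=n\otimes G[g],\qquad\norm{G[g]}_\A\ls\norm g_{C^\beta},\qquad\norm{G[g]}_{L^\infty}\ls\norm g_{C^0}.
\end{equation}

\begin{lem}\label{gauge}
There is a bounded operator $\G:X_0\to\A_c$ with $(\G\eta)^\perp=\eta$. It is also bounded from $X_1$ to $\A^1_c$, and in the $C^0$ and $C^1$ norms. For small $\vp\in\A^1_c$ there is a projection $\Pi(\vp)$ of $\A_c$ onto $\G X_0$ that depends smoothly on $\vp$. Its kernel consists of the fields tangent to the sheets of $\Phi(\Sigma)$, and $\Pi(0)v=\G v^\perp$.
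\end{lem}
\begin{proof}
Set $\Pi(\vp)v=v_0+v_1+v_2$, with the terms defined in turn as follows.
\begin{enumerate}
\item $v_0=\sum_x\chi_xv(x)$, where $x$ runs over the vertices and $\chi_x$ is a cutoff at $x$.
\item $v_1=\mathcal Wh$, where $h$ is the projection of $(v-v_0)\vert_\Gamma$ onto $e^\perp$ along $\p_e\Phi$.
\item $v_2$ is the projection of $v-v_0-v_1$ onto $\R n$ along the tangent plane of $\Phi(\Sigma)$.
\end{enumerate}
On $\Gamma$ the field $v-v_0-v_1$ is parallel to $\p_e\Phi$. Hence $v_2$ vanishes there and $\Pi(\vp)v$ is continuous. The range consists of all sums of a field $v_0$, a field $\mathcal Wh$ with $h\perp e$, and a normal field vanishing on $\Gamma$. It does not depend on $\vp$, and $\Pi(\vp)$ fixes it. A continuous tangent field vanishes at the vertices and is tangent to the lines, which identifies the kernel.

For $\vp=0$ the three steps use only $v^\perp$, and they make sense for every compatible $\eta$. Indeed, the six values of $\eta$ at a vertex obey three independent relations, so they are the normal components of a unique vector. This defines $\G$, and the bounds follow from those for $\mathcal W$.
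\end{proof}

\subsection{Test fields}

\begin{lem}\label{test}
Let $\C$ be a model cone and $B=B_1(0)$.
\begin{enumerate}
\item Each $\psi\in\N$ vanishing outside $B$ equals $v^\perp$ for some $v\in W_0(B)$ with $\norm{\nabla v}_{L^2}\ls\norm{\nabla\psi}_{L^2}$. If $\psi$ has zero flux out of each component of $B\setminus\C$, we may take $v$ solenoidal.
\item Each mean-zero $h\in L^2(B)$ equals $\dv v$ for some $v\in W_0(B)$ with $\norm v_{H^1}+\norm{v^\perp}_{H^1(\C)}\ls\norm h_{L^2}$.
\item Each $h\in L^2(\R^3)$ equals $\dv z$ for some $z\in\dot H^1$ that vanishes on $\C$ and obeys $\norm{\nabla z}_{L^2}\ls\norm h_{L^2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Near a ray of $\C$, add to $\psi_in_i$ on the $i$th sector the tangential part of $\frac23\sum_j\psi_jn_j$, multiplied by an angular cutoff. Here $\psi_j$ is transported to the $i$th sector by rotation about the ray. The resulting field has matching traces on the rays. It lies in $W^{1,3/2}$, since $\psi/\abs x\in L^{3/2}$. Hence it belongs to $H^{1/2}$ on the boundary of each component of $B\setminus\C$. The trace theorem and the Bogovskii operator give (1).

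For (2), correct the integrals of $h$ over the components with finitely many fixed smooth fields, and apply the Bogovskii operator in each component. For (3), apply it in each component of $B_R\setminus\C$ after subtracting the mean. The constant is independent of $R$ by scaling, and we let $R\to\infty$.
\end{proof}

We transfer vector fields between $\Sigma$ and $\mathsf T$ by the Piola transform of a chart. It preserves solenoidality and fluxes. It also preserves compatibility, because a linear map between two planar $120^\circ$ triods is conformal. Thus (1) holds in small balls around points of $\Sigma$. Both (1) and (2) hold in a large ball containing $\Sigma$.

\section{Elliptic theory in cones}\label{sec:cones}

Throughout this section $\C$ is a model cone and balls are centered at $0$ unless stated otherwise. We write
\[
a(u,v)=\int\nabla u:\nabla\bar v,\qquad b(\eta,\psi)=\int_\C\nabla\eta\cdot\nabla\bar\psi,
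\]
and we use the same notation on $\Sigma$.

\subsection{The Stokes problem with impermeable sheets}

\begin{prop}\label{impermeable}
There is $\alpha_1\in(0,1/6]$ with the following property. Let $u\in H^1(B_1)$ be solenoidal with $u^\perp=0$. Suppose that $a(u,v)=0$ for all solenoidal $v\in H^1_0(B_1)$ with $v^\perp=0$. Then
\[
\int_{B_\rho}\abs{\nabla u}^2\ls\rho^{1+2\alpha_1}\int_{B_1}\abs{\nabla u}^2\quad\text{for }\rho\le1.
\]
\end{prop}
\begin{proof}
We divide the proof into steps.

\emph{Step 1 - Localization:} Normalize $\norm{\nabla u}_{L^2}=1$. After subtracting a constant vector tangent to $\C$, we have $\norm u_{H^1}\ls1$. Multiply $u$ by a cutoff and correct the divergence in each component of an annulus minus $\C$. This is possible because no flux crosses $\C$. We get a solenoidal $\tilde u\in H^1_0(B_1)$ with $\tilde u^\perp=0$ that equals $u$ in $B_{1/2}$.

We can localize test fields to $B_{1/2}$ in the same way. Hence, for every solenoidal $v\in H^1_{loc}$ with $v^\perp=0$,
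\begin{equation}\label{annulus}
\abs{a(\tilde u,v)}\ls\norm v_{H^1(B_1\setminus B_{1/8})}.
\end{equation}

\emph{Step 2 - The pencil:} Write $x=r\sigma$ with $\sigma\in S^2$. Let $\mathcal V$ be the space of tangent fields $\xi\in H^1(S^2)$ with $\dv_S\xi\in H^1$ and $\xi\cdot n=0$ on $\C\cap S^2$. For $\xi,\xi'\in\mathcal V$ set
\[
U=\xi-\frac{\dv_S\xi}{2+z}\,\sigma,\qquad V=\xi'-\frac{\dv_S\xi'}{1-z}\,\sigma.
\]
Then $r^zU$ and $r^{-1-z}V$ are solenoidal. Their normal parts vanish, since $n\perp\sigma$. With $s=-z(z+1)$, define the bilinear form
\[
\mathfrak q_z(\xi,\xi')=\int_{S^2}\nabla_SU:\nabla_SV+s\,U\cdot V.
\]

This form is diagonal in vector spherical harmonics on the whole sphere. Let $Z$ be a normalized harmonic of degree $l\ge1$, and put $L=l(l+1)$. On $\sigma\times\nabla_SZ$ the multiplier is $s+L$. For the field $\nabla_SZ$ we use
\[
\int_{S^2}\abs{\nabla_S(\nabla_SZ+t\sigma Z)}^2=L^2-4tL+t^2(L+2),
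\]
polarized at $t=L/(2+z)$ and $t'=L/(1-z)$. Since $(2+z)(1-z)=s+2$, the multiplier is
\[
m_l=s+2L+\frac{L(L-6)}{s+2}.
\]
Suppose that $\Real s\ge0$. Then $\Real m_1\ge\Real s$, and for $l\ge2$ all three terms of $m_l$ have nonnegative real part. Let $\langle z\rangle=1+\abs z$, and note that $\norm U_{H^1}^2+\abs z^2\norm U_{L^2}^2$ has multiplier comparable to $\langle z\rangle^2+L+L^2\langle z\rangle^{-2}$ on gradients. For $-3/4\le\Real z\le1/6$ and $\Real s>0$, we conclude that
\begin{equation}\label{coercive}
\Real\mathfrak q_z(\xi,\bar\xi)\gtrsim\min\{1,\Real s\}\big(\norm U_{H^1}^2+\abs z^2\norm U_{L^2}^2\big).
\end{equation}

Near $z=0$ the family $\mathfrak q_z$ is holomorphic and Fredholm on $\mathcal V$. By \eqref{coercive}, its inverse is $O(1/\abs z)$ for small negative $z$. Thus the inverse has at most a simple pole at $0$, and no other pole in some disc around $0$. The kernel at $z=0$ consists of constant vectors $U$. Since $\Real s=(\operatorname{Im}z)^2-\Real z\,(\Real z+1)$, we can choose $\alpha_1>0$ so that $\Real s$ is bounded below by a positive constant on the strip $-3/4\le\Real z\le\alpha_1$ outside this disc.

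\emph{Step 3 - Shifting the contour:} The Mellin transform $\hat u(z)=\int_0^\infty r^{-z-1}\tilde u(r\sigma)\,dr$ is holomorphic for $\Real z<-1/2$. There it has the form $U$ for some $\xi(z)\in\mathcal V$, and
\[
\mathfrak q_z(\xi(z),\xi')=\int\nabla\tilde u:\nabla(r^{-1-z}V).
\]
By \eqref{annulus}, the right side pairs $r^{-1-z}V$ and its gradient with fixed $L^2$ functions on an annulus. It is therefore holomorphic in the strip. By Plancherel's theorem, its dual norm is uniformly square integrable on vertical lines.

Hence $\hat u$ continues to the strip with the same integrability, apart from a simple pole whose residue is a constant vector. We remove the pole by subtracting a cut-off constant from $\tilde u$. The Paley--Wiener theorem then gives $\int\abs x^{-1-2\alpha_1}\abs{\nabla\tilde u}^2\ls1$.
\end{proof}

\subsection{The Laplace problem on the sheets}

We call $h\in\N$ \emph{harmonic} in a ball if $b(h,\psi)=0$ for all $\psi\in\N$ vanishing outside that ball. The link computation in the next lemma is known; see for instance \cite{CES}.

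\begin{lem}\label{link}
A harmonic $h$ is an orthogonal sum of homogeneous harmonic functions with degrees in $\{0,1\}\cup[3/2,\infty)$. Those of degree $0$ are normal parts of constant vectors, and those of degree $1$ are normal parts of infinitesimal rotations.

Let $g$ be constant on each ray of $\mathsf T$ and orthogonal to it. There is a compatible piecewise linear $h$ with $\bb(n\otimes\nabla h)=g$ if and only if $\sum e_j\times g_j=0$.
\end{lem}
\begin{proof}
Separation of variables leads to $f''+\mu^2f=0$ on the arcs of $\C\cap S^2$. At each node the three values of $f$ sum to zero and the three derivatives agree. For $\mu=0$ we get the compatible constants. For $\mu>0$ the function $f'$ is continuous on the link and its outgoing derivatives sum to zero at the nodes.

The link of $\mathsf T$ is the complete graph on four nodes, with arcs of length $l=\arccos(-1/3)$. If $0<\mu l<\pi$, then $f'$ is determined by its nodal values. These form an eigenvector, with eigenvalue $\cos\mu l$, of the operator that averages over neighboring nodes. That operator has eigenvalues $1$ and $-1/3$, the latter with multiplicity three. Hence $\mu=1$, the eigenspace consists of rotations, and the next degree is at least $\pi/l>3/2$. For $\mathsf P$ and $\mathsf Y$ the degrees are integers and the assertions are immediate.

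The last claim is the Fredholm alternative on the link at $\mu=1$.
\end{proof}

\subsection{The coupled problem}

Let $\Lambda=\{\lambda\ne0\mid\abs{\arg\lambda}\le3\pi/4\}$. For $\ep\in\Lambda$ we set
\[
a_\ep(u,v)=a(u,v)+\ep\,b(u^\perp,v^\perp),\qquad E(u;B)=\int_B\abs{\nabla u}^2+\abs\ep\int_{\C\cap B}\abs{\nabla u^\perp}^2.
\]
After multiplication by $e^{-i(\arg\ep)/2}$, the form $a_\ep$ is coercive with respect to $E$, uniformly in $\ep$.

\begin{thm}\label{decay}
Let $\alpha=\alpha_1/2$, $\ep\in\Lambda$, $\C=\mathsf T$, and $x\in\R^3$. Suppose that $u$ is solenoidal in $B_R(x)$, has finite energy and compatible normal part, and satisfies $a_\ep(u,v)=0$ for all solenoidal $v\in W_0(B_R(x))$. Then
\[
E(u;B_\rho(x))\le C(\rho/R)^{1+2\alpha}E(u;B_R(x))\quad\text{for }\rho\le R,
\]
where $C$ is an absolute constant.
\end{thm}
\begin{proof}
In the first three steps $\C$ is any model cone and $x=0$. In Steps 1 and 2 we take $R=1$, $E(u;B_1)=1$, and $\rho\le1/4$. Constant vectors solve the equation and have zero energy, so we may subtract them freely.

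\emph{Step 1 - Large $\ep$:} Suppose that $\abs\ep\ge1$, and write $\xi=u^\perp$. Let $\psi\in\N$ vanish outside $B_r$. Its fluxes are $O(r^2\norm{\nabla\psi}_{L^2})$, and we remove them with finitely many fixed functions supported in $B_1$. Testing with the solenoidal lift from Lemma \ref{test} gives
\[
\abs{b(\xi,\psi)}\ls\big(\abs\ep^{-1}+r^2\abs\ep^{-1/2}\big)\norm{\nabla\psi}_{L^2}.
\]
We compare $\xi$ with its harmonic replacement in $B_r$ and use Lemma \ref{link}. With $r=\rho^{1/3}$, this yields
\[
\abs\ep\int_{\C\cap B_\rho}\abs{\nabla\xi}^2\ls(\rho/r)^2+r^4+\abs\ep^{-1}\ls\rho^{4/3}+\abs\ep^{-1}.
\]

Now subtract a constant vector so that $\norm\xi_{H^1}\ls\abs\ep^{-1/2}$. Parts (1) and (3) of Lemma \ref{test} give a solenoidal $v$ with $v^\perp=\xi$ in $B_{1/2}$ and $\norm{\nabla v}_{L^2}\ls\abs\ep^{-1/2}$. In $B_{1/2}$, the field $u-v$ differs from a solution of the problem in Proposition \ref{impermeable} by $O(\abs\ep^{-1/2})$ in $H^1$. Therefore
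\[
E(u;B_\rho)\ls\rho^{1+2\alpha_1}+\abs\ep^{-1}.
\]

\emph{Step 2 - Small $\ep$:} Suppose that $\abs\ep\le1$ and that $u$ has mean zero. The distribution $v\mapsto-\ep\int_{\C\cap B_1}\nabla u^\perp\cdot\nabla v^\perp$ has norm $O(\abs\ep^{1/2})$ in $H^{-2}$. Its convolution $u'$ with the Stokes kernel thus obeys $\norm{u'}_{L^2(B_1)}\ls\abs\ep^{1/2}$. The difference $h=u-u'$ solves the homogeneous Stokes system in $B_1$, so $\norm h_{C^2(B_{3/4})}\ls1$. It follows that $E(u';B_{3/4})\ls1$ and that $a_\ep(u',v)=-\ep\,b(h^\perp,v^\perp)$ for solenoidal $v\in W_0(B_{3/4})$.

Take $v=\chi^2u'-z$, where $\chi$ is a cutoff equal to $1$ on $B_{1/2}$ and $z$ corrects the divergence as in Lemma \ref{test}(2). Every term other than $\int\chi^2\abs{\nabla u'}^2+\ep\int_\C\chi^2\abs{\nabla u'^\perp}^2$ is $O(\norm{u'}_{L^2}+\abs\ep^{1/2})$. Hence $E(u';B_{1/2})\ls\abs\ep^{1/2}$, and
\[
E(u;B_\rho)\ls\rho^3+\abs\ep^{1/2}.
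\]

\emph{Step 3 - Iteration:} Rescaling $B_r$ to $B_1$ replaces $\ep$ by $\ep/r$. By Steps 1 and 2, there are absolute constants $\rho_0$ and $M$ such that $E(u;B_{\rho_0r})\le\rho_0^{1+2\alpha}E(u;B_r)$ unless $\abs\ep/r\in[1/M,M]$. This exception occurs for boundedly many of the radii $r=\rho_0^kR$, and for those we use the monotonicity of $E$.

\emph{Step 4 - Arbitrary centers:} Let $d_0\ge d_1\ge d_2$ be the distances from $x$ to the vertex, to the rays, and to $\mathsf T$. Consider the four ranges $r\ge2d_0$, $2d_1\le r\le cd_0$, $2d_2\le r\le cd_1$, and $r\le d_2$, with $c$ small. In each range $B_r(x)$ is comparable to a ball around a fixed point, in which $\mathsf T$ is a model cone centered at that point. The remaining radii fill at most three intervals of bounded logarithmic length. We apply Step 3 in each range.
\end{proof}

\section{The linear problem}\label{sec:linear}

\subsection{The resolvent estimate}

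For $\eta\in X_1$ let $B\eta=\bb(n\otimes\nabla\eta)$. By Lemma \ref{link}, applied to the linear part of $\eta$ at the vertices, $B\eta\in Y$. By Lemma \ref{force}, the functional $v\mapsto-\int_\Sigma(\nabla\eta-G[B\eta])\cdot\nabla v^\perp$ belongs to $\F$. Let $u[\eta]$ be its image under $\mathcal S$. The model operator is
\[
L_0(\lambda)\eta=(\lambda\eta-u[\eta]^\perp,\,B\eta).
\]

\begin{thm}\label{resolvent}
For $\lambda\in\Lambda$ with $\abs\lambda\ge1$, the map $L_0(\lambda):X_1\to X_0\times Y$ is an isomorphism. If $L_0(\lambda)\eta=(f,g)$, then
\begin{equation}\label{resest}
\abs\lambda\norm\eta_{X_0}+\norm\eta_{X_1}\ls\norm f_{X_0}+\norm g_{C^\beta}+\abs\lambda^\beta\norm g_{C^0}.
\end{equation}
\end{thm}
\begin{proof}
If $f=g=0$, then $u=u[\eta]$ lies in $W$, and Lemma \ref{force} gives $a(u,u)+\bar\lambda\,b(\eta,\eta)=0$. Hence $\eta=0$. It remains to construct a solution that obeys \eqref{resest}. We normalize the right side of \eqref{resest} to $1$, and write $\ep=1/\lambda$ and $G=G[g]$.

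\emph{Step 1 - Weak solution:} Let $\tilde f\in\A(\R^3)$ be the extension of $\G f$ from Lemma \ref{trace}. We seek $U=u+\tilde f\in W$ with $\dv U=\dv\tilde f$ and
\begin{equation}\label{weak}
a_\ep(U,v)=a(\tilde f,v)+\int_\Sigma G\cdot\nabla\bar v^\perp\quad\text{for all solenoidal }v\in W.
\end{equation}
Then $\eta=\ep U^\perp$ will solve $\lambda\eta-u^\perp=f$.

Split $G=G_1+G_2$, where $G_1=\chi(\abs\lambda d)G$ and $\chi$ is a cutoff at $0$. The field $G_2$ vanishes near $\Gamma$, and $\norm{G_2}_\A\ls\norm G_\A+\abs\lambda^\beta\norm G_{L^\infty}\ls1$. So Lemma \ref{force} applies to it. For $G_1$ and $r\le1$ we have
\[
\abs\lambda^{1/2}\norm{G_1}_{L^2(\Sigma\cap B_r)}\ls\norm g_{C^0}\,r^{1/2}\min\{1,\abs\lambda r\}^{1/2}\ls r^{1/2+\beta}.
\]
Thus the right side of \eqref{weak} is $O(E(v;\R^3)^{1/2})$, and it is $O(r^{1/2+\beta}E(v;B_r)^{1/2})$ for $v\in W_0(B_r)$. Lemma \ref{test}(2) and the Lax--Milgram theorem give a solution with $E(U;\R^3)\ls1$.

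\emph{Step 2 - Morrey bound for the velocity:} The Sobolev inequalities in $\R^3$ and on $\Sigma$ give
\begin{equation}\label{lower}
\int_{B_r}\abs U^2+\abs\ep\int_{\Sigma\cap B_r}\abs{U^\perp}^2\ls r^{1+2\beta}.
\end{equation}
Given $\delta>0$, there is $r_0>0$ such that every ball of radius $r_0$ either misses $\Sigma$ or lies in a chart whose derivative is within $\delta$ of a fixed orthogonal matrix. In the first case we use the empty cone. In the second we pass to the Piola transform, which we still call $U$. By \eqref{lower} and Poincar\'e's inequality for $v$, the flat form obeys
\[
\abs{a_\ep(U,v)}\le\big(C\delta E(U;B_r)^{1/2}+C_\delta r^{1/2+\beta}\big)E(v;B_r)^{1/2}
\]
for solenoidal $v\in W_0(B_r)$ and $r\le r_0$, once $r_0$ is small enough.

Lemma \ref{test}(3) provides $z$, vanishing on $\mathsf T$, with $\dv z=\dv U$ in $B_r$ and $\norm{\nabla z}_{L^2}\ls r^{1/2+\beta}$. Let $U'\in W_0(B_r)$ be the solenoidal field for which $U-z-U'$ solves the homogeneous problem in $B_r$. By coercivity and Theorem \ref{decay},
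\[
E(U;B_\rho)\le C\big((\rho/r)^{1+2\alpha}+\delta^2\big)E(U;B_r)+C_\delta r^{1+2\beta}.
\]
We fix $\delta$ small and apply the iteration lemma. Returning to $\Sigma$ with \eqref{lower}, we find that
\begin{equation}\label{morrey}
\norm u_{\A(\R^3)}+\abs\lambda\norm\eta_{X_0}\ls1,\qquad\int_{\Sigma\cap B_r}\abs{\nabla\eta}^2\ls r^{1+2\beta}.
\end{equation}

\emph{Step 3 - The equation for the surface:} By Lemma \ref{test}(2), on a large ball $B$ there is a pressure with $\norm p_{L^2(B)}\ls1$ such that
\[
\int_\Sigma(\nabla\eta-G)\cdot\nabla\bar v^\perp=-a(u,v)+\int p\dv\bar v\quad\text{for all }v\in W_0(B).
\]
In each chamber $\nabla p=\Delta u$. The Bogovskii operator then bounds the $L^2$ oscillation of $p$ on a Lipschitz patch of size $r$ by $Cr^{1/2+\beta}$. Since $1+2\beta<3$, summing over dyadic radii gives $\norm p_{L^2(B_r)}\ls r^{1/2+\beta}$ near $\Sigma$.

We now test with lifts of surface functions. For $\psi\in\N$ vanishing outside a small ball $B_r$, the rescaled Lemma \ref{test}(1) gives
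\begin{equation}\label{surf1}
\Big\vert\int_\Sigma(\nabla\eta-G)\cdot\nabla\psi\Big\vert\ls r^{1+\beta}\norm{\nabla\psi}_{L^2}.
\end{equation}
If $\psi$ is supported in an interior disc $D_r$, the usual trace theorem gives
\begin{equation}\label{surf2}
\Big\vert\int_\Sigma(\nabla\eta-G)\cdot\nabla\psi\Big\vert\ls r^{1/2+\beta}\norm\psi_{\dot H^{1/2}},
\end{equation}
where the norm is that of the extension by zero in local coordinates.

\emph{Step 4 - The $C^{1,\beta}$ estimate:} For $x\in\Sigma$, let $r_x$ be a small multiple of the minimum of $1$ and the distance from $x$ to the strata of lower dimension. In $B_{r_x}(x)$ we flatten $\Sigma$ to its tangent cone by a chart with orthogonal derivative at $x$. These charts can be chosen with uniform bounds.

Let $\mathcal P_x$ be the set of gradients of compatible piecewise linear functions $h$ on this cone such that $n\otimes(\nabla h-G(x))$ has no line force. Here $G(x)$ is constant on each sector. The affine space $\mathcal P_x$ is nonempty. At a vertex this follows from Lemma \ref{link} and $g\in Y$, and at other points it is obvious. Set
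\[
\mathcal X(x,r)=\min_{P\in\mathcal P_x}\int_{\Sigma\cap B_r(x)}\abs{\nabla\eta-P}^2.
\]

Let $h$ agree with $\eta$ on $\p B_r(x)$ and solve the flat problem with $G$ frozen at $x$. By \eqref{morrey}, \eqref{surf1}, and $G\in C^\beta$, we have $\norm{\nabla(\eta-h)}_{L^2}\ls r^{1+\beta}$. The function $h$ differs from a piecewise linear solution by a harmonic function, so Lemma \ref{link} yields
\[
\mathcal X(x,\rho)\ls(\rho/r)^3\mathcal X(x,r)+r^{2+2\beta}.
\]
Thus $\mathcal X(x,r)\ls r^{2+2\beta}$ for all $r\le r_x$, provided that this holds at $r=r_x$.

We check the bound at $r_x$ by induction on the dimension of the stratum of $x$. If $r_x\gtrsim1$, it follows from Step 1. Otherwise there is a point $y$ in a lower stratum with $B_{r_x}(x)\subset B_{Cr_x}(y)\subset B_{r_y}(y)$. The minimizer for $\mathcal X(y,Cr_x)$ is bounded, by telescoping. On the sectors through $x$ it satisfies the linear conditions defining $\mathcal P_x$ up to an error $O(r_x^\beta)$, which gives the bound.

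Campanato's characterization of H\"older spaces now gives $\norm\eta_{C^{1,\beta}}\ls1$. Moreover $\nabla\eta(x)\in\mathcal P_x$ for every $x$, which says that $B\eta=g$.

\emph{Step 5 - The $H^{3/2}$ estimate:} This step is a local form of the test function argument of \cite{GT}. Let $D_r$ be an interior disc centered at $x$. Let $\zeta=\chi(\eta-l)$, where $\chi$ is a cutoff at scale $r$ and $l$ is the first-order Taylor polynomial of $\eta$ at $x$ in local coordinates. Let $K$ be the Dirichlet Laplacian of $D_r$. From \eqref{surf2}, Step 4, and $G\in\A$, we get
\[
\abs{b(\zeta,\psi)}\ls r^{1/2+\beta}\norm{K^{1/4}\psi}_{L^2}\quad\text{for }\psi\in H^1_0(D_r).
\]
Take $\psi=K^{1/2}\pi_j\zeta$, where $\pi_j$ projects onto the first $j$ eigenfunctions of $K$. This gives $\norm{K^{3/4}\pi_j\zeta}_{L^2}\ls r^{1/2+\beta}$. Sending $j\to\infty$, we obtain $[\nabla\zeta]_{H^{1/2}}\ls r^{1/2+\beta}$. A covering argument gives $\norm\eta_{X_1}\ls1$. Finally, \eqref{weak} with smooth $v$ shows that $u=u[\eta]$.
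\end{proof}

\subsection{The time-dependent problem}

The next lemma is a standard dyadic multiplier argument; compare \cite{Ama}.

\begin{lem}\label{multiplier}
Let $m(\lambda):X_0\times Y\to X_1$ be holomorphic near $\{\Real\lambda\ge\omega\}$ and for all large $\lambda\in\Lambda$. Suppose that $\eta=m(\lambda)(f,g)$ obeys \eqref{resest} for large $\lambda\in\Lambda$. Then $m(\p_t)$ maps $\FF_0^\omega$ boundedly into $\E_0^\omega$.
\end{lem}
\begin{proof}
Extend the data by zero to $t<0$ and multiply by $e^{-\omega t}$. Let $\Delta_j$ be the Littlewood--Paley projections in time. On $\abs\tau\sim2^j$, Cauchy's estimates show that each derivative of $m(\omega+i\tau)$ gains a factor $2^{-j}$ in the norms of \eqref{resest}. The localized kernels are therefore uniformly integrable in those norms. Taking suprema in time,
\[
2^j\norm{\Delta_j\eta}_{X_0}+\norm{\Delta_j\eta}_{X_1}\ls\norm{\Delta_jf}_{X_0}+\norm{\Delta_jg}_{C^\beta}+2^{j\beta}\norm{\Delta_jg}_{C^0}\ls2^{-j\theta}\norm{(f,g)}_\FF.
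\]
The interpolation inequality
\begin{equation}\label{interp}
\norm\eta_{C^1}\ls\norm\eta_{X_0}^\beta\norm\eta_{X_1}^{1-\beta}
\end{equation}
then gives $\norm{\Delta_j\eta}_{C^1}\ls2^{-j(\theta+\beta)}\norm{(f,g)}_\FF$. These bounds characterize $\E$. By the Paley--Wiener theorem, $\eta$ vanishes for $t<0$.
\end{proof}

\section{The nonlinear problem}\label{sec:nonlinear}

\subsection{The nonlinear map and its linearization}

Let $\vp\in\A^1_c$ be small. We extend it to $\R^3$ by Whitney's linear Lipschitz extension and a cutoff, so that $\Phi=\id+\vp$ is bi-Lipschitz. If $\vp$ violates the $120^\circ$ law, the capillary force does not belong to $\F$. We therefore remove its line force and consider
\begin{equation}\label{pulled}
\int\nabla w\,A:\nabla v-p\cof\nabla\Phi:\nabla v=-\int_\Sigma\big(Q(\vp)-\LL\bb Q(\vp)\big):\nabla_\Sigma v,\qquad\cof\nabla\Phi:\nabla w=0,
\end{equation}
where $A=\det\nabla\Phi\,(\nabla\Phi^T\nabla\Phi)^{-1}$. Bounded functions act on $\M$ by multiplication. Hence Lemmas \ref{force} and \ref{stokes} give a unique solution $(w,p)\in\A(\R^3)\times\M$, which depends smoothly on $\vp$. Let $w(\vp)\in\A_c$ be its trace. If $\bb Q(\vp)=0$, then $w(\vp)=u\circ\Phi$, with $u$ as in \eqref{flow}.

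Let $P_Y$ be the projection of $C^\beta(\Gamma;\R^3)$ onto $Y$ defined as follows. It first removes the component along $e$. It then removes the torque at each vertex by subtracting a combination of three fixed smooth fields orthogonal to $e$ and supported near that vertex. Set
\[
\RR(\vp,y)=\Big(\big(\Pi(\vp)(y-w(\vp))\big)^\perp,\ P_Y\bb Q(\vp)\Big),\qquad L(\lambda)\eta=D\RR(0,w(0))[\G\eta,\lambda\G\eta].
\]

\begin{prop}\label{nonlinear}
For small $\vp\in\A^1_c$ and $y\in\A_c$, the map $\RR$ is smooth with values in $X_0\times Y$. Its second component is also smooth from $C^1$ to $C^0$. A path $\vp\in\E$ with small values solves \eqref{flow} if and only if $\RR(\vp,\p_t\vp)=0$. For all large $\lambda\in\Lambda$, the operator $L(\lambda)$ is an isomorphism and obeys \eqref{resest}.
\end{prop}
\begin{proof}
Smoothness follows from the algebra property and Lemma \ref{gauge}.

Suppose that $P_Y\bb Q(\vp)=0$. By the first identity in \eqref{identities}, $\bb Q(\vp)$ is then a combination of the fixed fields, up to a relative error $O(\norm\vp_{C^1})$. By the second identity, the coefficients of this combination are bounded by $O(\norm\vp_{C^1})$ times themselves. Hence $\bb Q(\vp)=0$. Together with Lemma \ref{gauge}, this proves the equivalence with \eqref{flow}. Differentiating \eqref{identities} at $\vp=0$ also shows that $\bb Q'(0)\vp\in Y$.

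Now let $\vp=\G\eta$. In a positively oriented orthonormal frame on a sheet,
\[
Q'(0)\vp:\nabla_\Sigma v=\sum_{i=1}^2(n\cdot\p_i\vp)(n\cdot\p_iv)+n\cdot(\p_1\vp\times\p_2v-\p_2\vp\times\p_1v).
\]
By Stokes' theorem, the last term gives a density on the sheet that is bounded by $C\norm\vp_{C^1}$, plus the boundary term $\pm\int(n\times\p_e\vp)\cdot v$. These boundary terms cancel along each line, because $n_1+n_2+n_3=0$. In the first term, $n\cdot\p_i\vp=\p_i\eta-\vp\cdot\p_in$.

The derivatives of the coefficients in \eqref{pulled} are bounded by $C\norm\vp_{C^1}$, and they multiply fixed elements of $\M$. The derivative of $\Pi$ does not contribute, since $y-w(\vp)$ vanishes at $(0,w(0))$. Using \eqref{Glift} and Lemma \ref{force}, we conclude that $(f,g)=(L(\lambda)-L_0(\lambda))\eta$ obeys
\[
\norm f_{X_0}+\norm g_{C^\beta}\ls\norm\eta_{C^1},\qquad\norm g_{C^0}\ls\norm\eta_{C^0}.
\]
By \eqref{interp}, the right side of \eqref{resest} for this pair is $O(\abs\lambda^{-\beta})$ times the left side. Theorem \ref{resolvent} and a Neumann series complete the proof.
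\end{proof}

\subsection{Local existence}

Let $\Psi$ be admissible and close to $\id$ in $C^2$. The capillary force of $\Psi(\Sigma)$ is a bounded density on the sheets, so it lies in $W^{-4/5,4}(\R^3)$. If $u_0$ is the corresponding velocity, then $w_0=u_0\circ\Psi$ is bounded in $W^{6/5,4}_{loc}$. With $J_s$ denoting mollification at scale $s$, we define
\begin{equation}\label{background}
\vp_*(t)=\Big(\Psi-\id+\int_0^tJ_sw_0\,ds\Big)\Big\vert_\Sigma\quad\text{for }0\le t\le1.
\end{equation}
Locally we have $W^{1,4}\subset\A(\R^3)$ and $W^{6/5,4}\subset C^{9/20}$. The usual mollifier estimates then give
\begin{equation}\label{backreg}
\vp_*\in C^{1/5}(\A^1)\cap C^{9/20}(C^1),\qquad\p_t\vp_*\in C^{1/5}(\A),\qquad\RR(\vp_*(0),\p_t\vp_*(0))=0.
\end{equation}
The background moves with the full initial velocity, including its tangential part. This is why $L(\lambda)$ contains no first-order transport term.

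\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{nonlinear} and Lemma \ref{multiplier}, $L(\p_t)$ has a right inverse from $\FF_0^\omega$ to $\E_0^\omega$ for large $\omega$. It is injective by the Laplace transform. Data on $[0,T]$ can be extended as constants for $t\ge T$, and the inverse is causal. Hence $L(\p_t):\E_0\to\FF_0$ is an isomorphism on $[0,T]$, with bounds independent of $T\le1$.

Define $\mathcal Z(\eta)=\RR(\vp_*+\G\eta,\p_t\vp_*+\G\p_t\eta)$. By \eqref{backreg}, it maps small elements of $\E_0$ into $\FF_0$. On $[0,T]$, the pair $(\vp_*,\p_t\vp_*)$ differs from $(0,w(0))$ by $O(\delta+T^{1/10})$ in the three norms that make up $\E$. Since $\RR$ is smooth,
\[
\norm{\mathcal Z(0)}_\FF\ls\delta+T^{1/10},\qquad\norm{D\mathcal Z(\eta)-L(\p_t)}\ls\delta+T^{1/10}+\norm\eta_\E.
\]
For small $\delta$ and $T$, the map $\eta\mapsto\eta-L(\p_t)^{-1}\mathcal Z(\eta)$ is thus a contraction on a small ball of $\E_0$. Its fixed point solves \eqref{flow}.

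The contraction argument also works with $\theta/2$ in place of $\theta$. Suppose that another solution in $\E_0$ agrees with ours up to time $t_0$. In the norm with exponent $\theta/2$, it lies in the small ball on a slightly longer interval, so the two agree there as well. This proves uniqueness.

By compactness, $w_0$ depends continuously on $\Psi$ in $W^{1+s,4}_{loc}$ for $s<1/5$. Hence $\vp_*$ and $\eta$ depend continuously on $\Psi$ in $\E$. Finally, $\frac d{dt}V_k$ is the flux of $\p_t\Phi$ through the boundary of the $k$th chamber. This equals the flux of $u$, which is zero.
\end{proof}

\subsection{Global existence and decay}

\begin{proof}[Proof of Theorem \ref{global}]
Now $w(0)=0$. Choose smooth $\zeta_k\in X_1$ with $c_j(\zeta_k)=\delta_{jk}$, and add $\sum_k(V_k(\vp)-V_k(0))\zeta_k$ to the first component of $\RR$. We keep the names $\RR$ and $L$. The new term is of lower order, so $L(\lambda)$ still obeys \eqref{resest} for large $\lambda\in\Lambda$. Since $X_1$ embeds compactly in $X_0$, each $L(\lambda)$ is Fredholm of index zero, and $L(\lambda)^{-1}$ is meromorphic.

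\emph{Step 1 - The spectrum:} Subtract the constant $p_k$ from the pressure in the $k$th chamber in \eqref{pulled}. The force becomes $-\J'(\vp)$ plus the term involving $\LL$, and it vanishes at $\vp=0$. Suppose that the second component of $L(\lambda)\eta$ is zero. Then $\bb Q'(0)\G\eta=0$, and the linearized velocity is $u=-\mathcal S\J''(0)\G\eta$. By \eqref{Qform} and Lemma \ref{force},
\begin{equation}\label{linid}
a(u,v)+\Q(\eta,\bar v^\perp)=0\quad\text{for all solenoidal }v\in W.
\end{equation}
Let $\mathcal K$ be the space of normal parts of infinitesimal rigid motions. Since $\J$ and the $V_k$ are invariant under rigid motions, $\Q(\mathcal K,\cdot)=0$ and $L(0)\mathcal K=0$.

Suppose that $L(\lambda)\eta=0$ with $\Real\lambda\ge0$. Applying $c_k$ to the first component gives $(\lambda+1)c_k(\eta)=0$. Hence $c_k(\eta)=0$ and $u^\perp=\lambda\eta$. Taking $v=u$ in \eqref{linid}, we get $a(u,u)+\bar\lambda\Q(\eta,\bar\eta)=0$, so $u=0$ by stability. If $\lambda\ne0$, then $\eta=0$. If $\lambda=0$, we take for $v$ a solenoidal lift of $\eta$. This gives $\Q(\eta,\bar\eta)=0$, so $\eta\in\mathcal K$.

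Next suppose that $L(0)\eta=(-\xi,0)$ with $\xi\in\mathcal K$. Then $c_k(\eta)=0$ and $u^\perp=\xi$, and \eqref{linid} gives $a(u,u)=0$. Hence $\xi=0$, and there is no Jordan chain.

It follows that for some $\omega\in(0,1/2)$, the only pole of $L(\lambda)^{-1}$ in $\{\Real\lambda>-2\omega\}$ is a simple pole at $0$. Its residue $R_0$ takes values in $\mathcal K$.

\emph{Step 2 - The linear isomorphism:} Let $\chi(t)$ be a smooth cutoff that equals $1$ near $0$ and vanishes for $t\ge1$. We claim that
\begin{equation}\label{iso}
\E_0^{-\omega}\times\mathcal K\ni(\eta,\xi)\mapsto L(\p_t)\big(\eta+(1-\chi)\xi\big)\in\FF_0^{-\omega}
\end{equation}
is an isomorphism. It is injective by the Laplace transform. For surjectivity, write
\[
L(\lambda)^{-1}=m(\lambda)+\frac{R_0}{\lambda(\lambda+1)}.
\]
Lemma \ref{multiplier} applies to $m$ with weight $-\omega$. The second term gives the solution of $y''+y'=R_0(f,g)$ with zero initial data. This solution converges to some $\xi\in\mathcal K$, and $y-(1-\chi)\xi\in\E_0^{-\omega}$.

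\emph{Step 3 - The fixed point:} Choose a linear map assigning to each $\xi\in\mathcal K$ an infinitesimal rigid motion with normal part $\xi$, and let $R_\xi$ be its exponential. We seek
\[
\vp=\chi\vp_*+(1-\chi)(R_\xi-\id)+\G\eta,\qquad(\eta,\xi)\in\E_0^{-\omega}\times\mathcal K.
\]
The force of $\Psi(\Sigma)$ differs from constant pressure jumps by $O(\norm{\Psi-\id}_{C^2})$, so $\norm{\vp_*}_\E\ls\norm{\Psi-\id}_{C^2}$.

We have $\RR(R_\xi-\id,0)=0$. Together with \eqref{backreg} and the volume condition on $\Psi$, this shows that $(\eta,\xi)\mapsto\RR(\vp,\p_t\vp)$ is a $C^1$ map into $\FF_0^{-\omega}$. Its value at $(0,0)$ is $O(\norm{\Psi-\id}_{C^2})$. Its derivative differs from \eqref{iso} by $O(\delta+\norm{(\eta,\xi)})$. The contraction principle gives a zero with $\norm{(\eta,\xi)}\ls\norm{\Psi-\id}_{C^2}$.

\emph{Step 4 - Removing the volume term:} Let $v_k=V_k(\vp)-V_k(0)$. The modified equation says that $\p_t\Phi-u\circ\Phi+\sum v_k\G\zeta_k$ is tangent to $\Sigma(t)$. Therefore
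\[
\dot v_j=-\sum_kv_k\,V_j'(\vp)\G\zeta_k.
\]
Since $v_k(0)=0$, the $v_k$ vanish identically. Thus $\Phi$ solves \eqref{flow}, and the estimate holds with $R=R_\xi$.
\end{proof}

\appendix

\section{The standard triple bubble}\label{sec:triple}

Milman--Neeman \cite{MN} proved that the standard triple bubble has the least area among all clusters in $\R^3$ that enclose the same three volumes. Hence $\Q\ge0$ on volume-preserving variations, and only the case of equality needs proof. Our argument is a linearized form of Hopf's method of holomorphic quadratic differentials.

\begin{proof}[Proof of Theorem \ref{triple}]
Let $\eta$ be as in Definition \ref{strict}, with $\Q(\eta,\eta)=0$ and $\gamma<1$. Then $\Q(\eta,\cdot)$ is a linear combination of the $c_k$. So, to first order, the variation preserves the $120^\circ$ law and changes the mean curvatures by jumps of constant pressures. In particular $\Delta\eta+\abs{\mathrm{II}}^2\eta$ is constant on each sheet, and $\eta$ is smooth up to the lines away from the vertices. After subtracting a translation, we may assume that $\eta$ vanishes at one vertex.

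\emph{Step 1 - The trace-free Hessian:} The sheets are spherical or flat. On such a sheet the variation of the trace-free second fundamental form $\mathrm{II}^\circ$ is, up to sign, the trace-free Hessian $\nabla^2_\circ\eta$. The equation for $\eta$ makes this tensor divergence free.

Along a line, the $120^\circ$ law gives $\sum\mathrm{II}_i(e,e)=0$. The mean curvatures also sum to zero, since they are pressure jumps. Thus $\sum\mathrm{II}^\circ_i(e,e)=0$, and linearizing gives $\sum\nabla^2_\circ\eta_i(e,e)=0$.

\emph{Step 2 - Transfer to the cone:} Map $\Sigma$ to $\mathsf T$ by a M\"obius transformation that sends the chosen vertex to $\infty$, and let $h$ be the transported normal variation. Angles are conformally invariant, and $\mathrm{II}^\circ$ is conformally covariant. Hence $S=\nabla^2_\circ h$ is divergence free on each sector, and on each ray
\[
\sum h_i=0,\qquad\p_\nu h_1=\p_\nu h_2=\p_\nu h_3,\qquad\sum S_i(\nu,\nu)=0.
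\]
Differentiating the second condition along the ray shows that $S_i(e,\nu)$ does not depend on $i$.

Rescaled Schauder estimates on annuli around the two vertices give $\nabla h=O(1)$ on all of $\mathsf T$. They also give $S=O(r^{\gamma-1})$ as $r\to0$ and $S=O(r^{-1-\gamma})$ as $r\to\infty$. Now integrate $\abs S^2=\dv(S\nabla h)$ over $\mathsf T\cap\{r_1<r<r_2\}$. The boundary terms on the rays are
\[
\sum_iS_i(\nu,\nu)\p_\nu h_i+S_i(e,\nu)\p_eh_i=0.
\]
Those on the arcs are $O(r_1^\gamma+r_2^{-\gamma})$. Hence $S=0$. Since $\nabla h$ is bounded, $h$ is piecewise affine. By Lemma \ref{link}, it is the normal part of an infinitesimal rigid motion. Therefore $\eta=X^\perp$ for a M\"obius vector field $X$.

\emph{Step 3 - The volume constraints:} The function $\dv X$ is affine. Since $c_k(\eta)=0$, it vanishes at the three centroids. These are not collinear, so the affine functions vanishing there form a one-dimensional space.

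Let $X_0$ be the M\"obius field that corresponds to the dilation of $\mathsf T$. It is tangent to $\Sigma$, so $\dv X_0$ lies in the same space, and $\dv X_0\ne0$ at the vertices. Hence $X-tX_0$ is solenoidal for some $t$. A solenoidal M\"obius field is an infinitesimal rigid motion, and $\eta=(X-tX_0)^\perp$.

For equal volumes, the three chambers are congruent and lie in the three $120^\circ$ wedges around an axis. Their centroids then form an equilateral triangle, and they remain non-collinear for nearby volumes.
\end{proof}

\end{document}
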